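\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\newcommand\unnumberedfootnote[1]{{\renewcommand{\thefootnote}{}\footnotetext{#1}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\wick}[1]{{:}\,#1\,{:}}
\newcommand{\step}[1]{\par\medskip\noindent{\sc Step #1.}}
\def\bpf{\noindent{\sc Proof: }}
\def\epf{\hfill$\blacksquare$\par\medskip}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
\title{``Trees at the frontier'': the KPZ equation and directed polymer\\ genealogies for an expanding population}
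\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\unnumberedfootnote{\emph{AMS 2020 subject classification.} {\tt 60H15} (Primary) {\tt 60J70, 60K35, 92D25} (Secondary).}
\unnumberedfootnote{\emph{Keywords and phrases.} {\tt Density-dependent growth, stochastic travelling wave, KPZ equation, genealogy, directed polymer, local time.}}

\begin{abstract}
We study a population with density-dependent growth (a strong Allee effect) and demographic noise that invades a two-dimensional habitat. The carrying capacity and the width of the habitat are of order $N$, and time is of order $N^2$. We prove that the front converges to the Cole--Hopf solution of the Kardar--Parisi--Zhang equation, jointly with the frequencies of neutral types along the front. In the limit, ancestral lineages are continuum directed polymers in the noise that drives the front, and they coalesce at a rate proportional to their collision local time. All coefficients are explicit in terms of the travelling wave. The model is not a height process and we use no invariant measure. The proof rests on a Cole--Hopf transform that is only approximate, and whose error we average out order by order.
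\end{abstract}

\section{Introduction}
A {\em population with density-dependent growth that invades a two-dimensional habitat} can be modelled by the stochastic reaction--diffusion system
\begin{equation}\label{model}
\partial_tu_j=\tfrac12\partial_x^2u_j+\tfrac12\Delta u_j+u_j\,g(u_j)+\sigma\sqrt{\frac{u_j(1-u_j)}N}\,\dot\eta_j,\qquad x\in\R,\ j\in\Z_N:=\Z/N\Z .
\end{equation}
Here $u_j(t,x)\in[0,1]$ is the density in units of the carrying capacity $N/\sigma^2$, with $\sigma>0$ fixed, $\Delta u_j=u_{j+1}-2u_j+u_{j-1}$, and the $\dot\eta_j$ are independent space-time white noises. The habitat is a cylinder made of $N$ parallel lines. One coordinate is discrete because this noise is too singular in the continuous plane. The growth rate $g$ is smooth, and expresses cooperation at low density and competition at high density. With $f(u):=ug(u)$, we assume that for some $\vartheta\in(0,1)$
\begin{equation}\label{allee}
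g<0\text{ on }[0,\vartheta),\qquad g>0\text{ on }(\vartheta,1),\qquad g(1)=0>g'(1),\qquad \int_0^1f(u)\,du>0 .
\end{equation}
Without noise there is then a planar wave $U(x-ct)$, which decreases from $1$ to $0$ and has speed $c>0$.

Density dependence destroys the branching property, and with it the usual access to the genealogy. In the absence of space, Le, Pardoux and Wakolbinger \cite{LPW} obtained a genealogical forest for Feller's diffusion with logistic growth by ranking the competitors, and Ba and Pardoux \cite{BP} extended this to general growth rates. In an expanding population it is geography that ranks the individuals, since only those at the front leave descendants at later fronts. On a single line, Hallatschek and Nelson \cite{HN} predicted the resulting coalescence rate. Etheridge and Penington \cite{EP} proved, for a Moran model of a bistable wave, that the genealogy is Kingman's coalescent. The fluctuations of the front on a single line are studied in \cite{BHK,EFHP}.

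The question behind the present paper is what the front and its trees look like when the front is a curve. In growing microbial colonies, neutral types segregate into sectors whose boundaries wander superdiffusively \cite{HHRN}. The accepted explanation is that the front obeys the equation of Kardar, Parisi and Zhang \cite{KPZ}, and that lineages are steered by its slope. Coupled equations for the front and the types have been proposed on this basis, see \cite{HK}. We derive such a description from \eqref{model}.

As in \cite{HN,DF}, we read the genealogy from neutral markers. Split $u=v^1+\dots+v^d$ into types $v^i\ge0$, with
\begin{equation}\label{types}
\begin{gathered}
\partial_tv^i_j=\tfrac12\partial_x^2v^i_j+\tfrac12\Delta v^i_j+g(u_j)v^i_j+\dot M^i_j,\\
d\la M^i_j(\chi),M^l_k(\chi)\ra_t=\frac{\sigma^2}N\,\delta_{jk}\int(\delta_{il}v^i_j-v^i_jv^l_j)\,\chi^2\,dx\,dt,
\end{gathered}
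\end{equation}
where the $M^i_j$ are continuous martingale measures. Continuous weak solutions are obtained by the usual approximations (cf.\ \cite{Sh,DF}), and our results hold for any choice of solution. Let $\T=\R/\Z$. We start from
\begin{equation}\label{init}
v^i_j(0,x)=p^i_0(j/N)\,U\big(x-H_0(j/N)\big),
\end{equation}
where $H_0$ and the probability vector $p_0=(p^1_0,\dots,p^d_0)$ are $\frac12$-H\"older functions on $\T$.

The coefficients of the limit are $c$ and the two numbers $\nu,\kappa$ given by
\begin{equation}\label{const}
\psi=\frac{-U'e^{2cx}}{\int U'^2e^{2cx}dx},\quad \varphi=\frac{Ue^{2cx}}{\int U^2e^{2cx}dx},\quad
\nu=\sigma^2\!\int U(1-U)\psi^2dx,\quad \kappa=\sigma^2\!\int U\varphi^2dx .
\end{equation}
Consider continuous fields $Y^1,\dots,Y^d\ge0$ on $\R_+\times\T$, with sum $Z$ and with $Y^i(0)=e^{cH_0}p_0^i$, that solve the following martingale problem. For each smooth $\theta$, the processes $\la Y^i(t),\theta\ra-\frac12\int_0^t\la Y^i(r),\theta''\ra dr$ are local martingales with brackets
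\begin{equation}\label{MP}
\int_0^t\big\la c^2\nu\,Y^iY^l+\kappa\,(\delta_{il}ZY^i-Y^iY^l),\ \theta^2\big\ra\,dr .
\end{equation}
Put $H=c^{-1}\log Z$ and $p^i=Y^i/Z$. Formally,
\[
\partial_tH=\tfrac12\partial_y^2H+\tfrac c2(\partial_yH)^2+\sqrt\nu\,\dot\eta,\qquad
\partial_tp^i=\tfrac12\partial_y^2p^i+c\,\partial_yH\,\partial_yp^i+\sqrt{\kappa p^i(1-p^i)}\,\dot\eta^i,
\]
with white noises $\dot\eta^i$ independent of $\dot\eta$. The rigorous statement is

\begin{proposition}\label{limit}
The martingale problem \eqref{MP} has a solution, which is unique in law. The field $Z$ is the strictly positive solution of
\begin{equation}\label{SHE}
\partial_tZ=\tfrac12\partial_y^2Z+c\sqrt\nu\,Z\dot\eta
\end{equation}
for a white noise $\dot\eta$, so that $H$ is the Cole--Hopf solution of the KPZ equation. Moreover, $\E[\prod_{a=1}^np^{i_a}(t,y_a)\,|\,\eta]$ is the probability, given $\eta$, that the following procedure assigns the types $i_1,\dots,i_n$.
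\begin{itemize}
\item Run independent directed polymers $B^1,\dots,B^n$ backwards from $(t,y_1),\dots,(t,y_n)$ in the environment of \eqref{SHE} (see Section \ref{appSHE}).
\item Each pair $a<b$ of lineages still present merges at rate $\kappa\,dL^{ab}_r$, where $L^{ab}_r=\int_0^r\delta(B^a_s-B^b_s)ds$. The merged lineage follows $B^a$.
\item Each lineage that reaches time $0$ independently draws a type from $p_0$ at its position, and passes it on to its descendants.
\end{itemize}
\end{proposition}

The main result says that this is the scaling limit of \eqref{types}.

\begin{theorem}\label{main}
Assume \eqref{allee} and \eqref{init}. There are deterministic speeds $c_N\to c$ and continuous random fields $H^N$ and $p^N=(p^{N,1},\dots,p^{N,d})$ on $\R_+\times\T$ with the following properties. For all $T,x_0>0$ and all $i$, in probability,
\begin{gather*}
\sup_{t\le T,\ j,\ x}\big|u_j\big(N^2t,\ x+c_NN^2t+H^N(t,j/N)\big)-U(x)\big|\to0,\\
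\sup_{t\le T,\ j,\ x\ge-x_0}\big|v^i_j\big(N^2t,\ x+c_NN^2t+H^N(t,j/N)\big)-p^{N,i}(t,j/N)\,U(x)\big|\to0 .
\end{gather*}
Furthermore, $(H^N,p^N)\Rightarrow(H,p)$ for the topology of locally uniform convergence.
\end{theorem}

Proposition \ref{limit} is proved in Section \ref{seclimit} by a moment duality, conditionally on $\eta$. In Section \ref{secCH} we attach to each line a position $h_j$ and a type frequency $p_j$, and show that $e^{ch_j}p_j$ solves a discrete stochastic heat equation up to an error. Local fluctuations have size $\eps=N^{-1/2}$, and the error has size $\eps^2$. It acts during a time $\eps^{-4}$, so its terms of orders $2$, $3$ and $4$ all matter. Section \ref{secexp} expands conditional expectations over short times to this precision. The core of the paper is Theorem \ref{averaging} in Section \ref{secav}, which says that the whole error amounts to a change of speed. We pass to the limit in Section \ref{secend}. The Appendix states the facts that we use about travelling waves, random walks and the stochastic heat equation.

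The KPZ equation was first derived from a microscopic model by Bertini and Giacomin \cite{BG}, through an exact Cole--Hopf transform. The use of an approximate transform goes back to Dembo and Tsai \cite{DT}. Other routes rely on explicit invariant measures \cite{GJ} or on regularity structures \cite{HQ}. Our weak noise scaling is the one considered for interface models in \cite{HQ} and by Adhikari and Chatterjee \cite{AC}. All these works start from the dynamics of a height function or of its gradient. We know of no earlier derivation from a reaction--diffusion front with demographic noise, with or without the genealogy. The formulas for $\kappa$ and $\nu$ are those predicted for a single line in \cite{HN,BHK}. Replacing a fast observable by its conditional expectation is a form of the perturbed test function method \cite{Ku}.

\section{Proof of Proposition \ref{limit}}\label{seclimit}
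A solution will be constructed in Section \ref{secend}. Here we let $Y$ be any solution, from any continuous initial value with $Z(0)>0$, and we put $\beta=c\sqrt\nu$.

\step1 The term with $\kappa$ in \eqref{MP} vanishes when summed over $l$. Hence $Z$ solves \eqref{SHE}, and the bracket of $Y^i$ with $\eta$ has density $\beta Y^i$. By Proposition \ref{factSHE}, $Z$ is a strictly positive function of $\eta$. Since $Y^i\le Z$, all moments of $Y^i$ are locally bounded.

\step2 We add a label $*$ with $Y^*:=Z$ and $p^*:=1$. For a bounded smooth function $\chi$ let $\mathcal E_t=\exp(\int_0^t\!\int\chi\,d\eta-\frac12\int_0^t\!\int\chi^2)$. For $\mathbf i\in\{1,\dots,d,*\}^n$ put $\Phi^{\mathbf i}(t,\mathbf y)=\E[\mathcal E_t\prod_aY^{i_a}(t,y_a)]$. It\^o's formula for $r\mapsto\mathcal E_r\prod_a(e^{(t-r)\partial_y^2/2}Y^{i_a}(r))(y_a)$ shows that $\Phi$ is a mild solution of
\begin{equation}\label{mom}
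\partial_t\Phi=\sum_a\big(\tfrac12\partial_{y_a}^2+\beta\chi(t,y_a)\big)\Phi+\sum_{a<b}\delta(y_a-y_b)\,(\beta^2+\kappa\,\mathcal C_{ab})\Phi .
\end{equation}
Here $(\mathcal C_{ab}\Phi)^{\mathbf i}=0$ if $i_a$ or $i_b$ is $*$. Otherwise $(\mathcal C_{ab}\Phi)^{\mathbf i}=\mathbf 1_{\{i_a=i_b\}}\Phi^{\mathbf i'}-\Phi^{\mathbf i}$, where $\mathbf i'$ is $\mathbf i$ with $i_b$ replaced by $*$.

The heat semigroup at time $r$ maps $\delta(y_a-y_b)\Phi$ to a function bounded by $C(1+r^{-1/2})\|\Phi\|_\infty$. So \eqref{mom} has only one locally bounded solution, the sum of its Picard series. By the Markov property, this series is the expectation of a time-ordered exponential along independent Brownian motions $B^a$ started at $y_a$. Its scalar part factors out. The matrix $\mathcal C_{ab}$ generates the move ``merge $b$ into $a$, and discard the outcome if the prescribed types differ''. Therefore
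\begin{equation}\label{FK}
\Phi^{\mathbf i}(t,\mathbf y)=\mathbf E\Big[\exp\Big(\beta\sum_a\int_0^t\chi(t-r,B^a_r)dr+\beta^2\sum_{a<b}L^{ab}_t\Big)\prod_aZ(0,B^a_t)\ \Psi^{\mathbf i}(B)\Big],
\end{equation}
where $\Psi^{\mathbf i}(B)$ is the probability, given the paths, that the procedure in Proposition \ref{limit} yields $\mathbf i$.

\step3 Let $\mathbf Q$ be the joint law of the $n$ polymers given $\eta$. We claim that for every bounded measurable $\Psi$, the expectation $\E[\mathcal E_t\prod_aZ(t,y_a)\,\mathbf Q(\Psi)]$ equals the right side of \eqref{FK} with $\Psi$ in place of $\Psi^{\mathbf i}$.

Suppose first that $\Psi$ is a product of positive continuous functions of the $B^a_r$ at finitely many times. Then $\prod_aZ(t,y_a)\mathbf Q(\Psi)$ is a product of solutions of \eqref{SHE} which are multiplied by these functions at the corresponding times. The claim follows by using \eqref{mom}, without the terms $\mathcal C_{ab}$, between those times. Both sides are finite measures in $\Psi$, so the claim holds in general. In particular the $L^{ab}$ exist $\mathbf Q$-a.s.

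The variables $\mathcal E_t$ span a dense subspace of $L^2(\eta|_{[0,t]})$. Taking $\Psi=\Psi^{\mathbf i}$ therefore gives
\[
\E\Big[\prod_ap^{i_a}(t,y_a)\,\Big|\,\eta\Big]=\mathbf Q(\Psi^{\mathbf i}),
\]
which is the asserted formula. Since $p$ is bounded, these moments determine the law of $Y(t)$. This is true for every initial value, and uniqueness in law follows from Theorem 4.4.2 in \cite{EK}.\epf

\section{An approximate Cole--Hopf transform}\label{secCH}
From now on we use coordinates that move at speed $c$, which adds $c\partial_x$ to the generator. We put $\eps=N^{-1/2}$ and $\nabla y_j=y_{j+1}-y_j$, and write $|k|$ for the distance from $k$ to $0$ in $\Z_N$. We let $v$ stand for any one of the types, and $M^u,M^v$ for the noises of $u$ and $v$.

Suppose that $u_j$ is within a small fixed distance of a translate of $U$ in the supremum norm. Since $\la U,\psi'\ra=1$, the implicit function theorem lets us define $h_j$, and then $p_j\in[0,1]$, by
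\begin{equation}\label{hp}
\la u_j,\psi(\cdot-h_j)\ra=\la U,\psi\ra,\qquad p_j=\frac{\la v_j,\varphi(\cdot-h_j)\ra}{\la u_j,\varphi(\cdot-h_j)\ra}.
\end{equation}
A {\em frame} is a triple $(j,a,b)\in\Z_N\times\R\times[0,1]$. The {\em deviation} $X=(X_k)_{k\in\Z_N}$ in this frame is given by
\[
X_k=(W_k,V_k),\qquad W_k=u_{j+k}(\cdot+a)-U,\qquad V_k=(v_{j+k}-b\,u_{j+k})(\cdot+a).
\]
Note that $|W|,|V|\le1$. We measure deviations by
\[
\|X_k\|=\sup|W_k|+\sup(|V_k|/\omega),\qquad\omega(x)=1+e^{-cx}.
\]
The weight discounts the types that the front has left behind. In a fixed frame,
\begin{equation}\label{eqX}
dX=\big(\mathcal AX+\tfrac12\Delta X+R\big)dt+dM,\qquad M=(M^u,\ M^v-bM^u),
\end{equation}
where the noise is read in the frame, and
\begin{gather*}
\mathcal A=\tfrac12\partial_x^2+c\partial_x+\mathrm{diag}\big(f'(U),g(U)\big),\\
R=\big(f(U+W)-f(U)-f'(U)W,\ \ (g(U+W)-g(U))V\big).
\end{gather*}
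The brackets of the first component of $M$ with itself and with the second have densities
\begin{equation}\label{brX}
\sigma^2\eps^2(U+W)(1-U-W)\qquad\text{and}\qquad\sigma^2\eps^2\,V(1-U-W).
\end{equation}

Let $P_r=e^{r\Delta/2}$, with kernel $\pi_r$, and let $S_r=P_re^{r\mathcal A}$. By Lemma \ref{gap}, $e^{r\mathcal A}$ converges exponentially fast to the projection
\[
\Pi(W,V)=\big(-\la W,\psi\ra U',\ \la V,\varphi\ra U\big).
\]
From \eqref{hp} we have, for small $\|X_k\|$,
\begin{equation}\label{lin}
h_{j+k}-a=\la W_k,\psi\ra+O(\|X_k\|^2),\qquad p_{j+k}-b=\la V_k,\varphi\ra+O(\|X_k\|^2).
\end{equation}

\begin{definition}
A {\em monomial} of {\em order} $i+2l$ is a function
\[
X\mapsto\eps^{2l}\int X(z_1)\cdots X(z_i)\,\mu(dz_1\dots dz_i),\qquad i,l\ge0,
\]
where $\mu$ is a deterministic signed measure on $(\R\times\Z_N)^i$, each factor is a $W$ or a $V$, and at most one factor is a $V$. Its {\em mass} is the total variation of $\mu$, weighted by $\omega$ at the position of the factor $V$ if there is one. A polynomial is {\em admissible} if it has the form $bQ'+Q''$, where the monomials of $Q'$ contain no $V$ and those of $Q''$ contain one.
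\end{definition}

\begin{lemma}\label{ito}
As long as \eqref{hp} makes sense,
\[
dh_j=(\tfrac12\Delta h_j+\alpha_j)dt+dM^h_j,\qquad dp_j=(\tfrac12\Delta p_j+\tilde\alpha_j)dt+dM^p_j,
\]
with continuous martingales that are orthogonal for different $j$. In any frame $(j,a,b)$, the quantities
\[
h_j-a,\ \ \alpha_j,\ \ \tfrac d{dt}\la M_j^h\ra\qquad\text{and}\qquad p_j-b,\ \ \tilde\alpha_j,\ \ \tfrac d{dt}\la M^h_j,M^p_j\ra
\]
are fixed smooth functions of $(\eps^2,X_{-1},X_0,X_1)$ near $0$, whose Taylor terms are monomials of finite mass. The first three do not depend on $V$, and the last three are linear in $V$. The expansions of $\alpha_j$ and $\tilde\alpha_j$ start at order $2$, that of $\frac d{dt}\la M^h_j\ra$ starts with $\nu\eps^2$, and that of $\frac d{dt}\la M^h_j,M^p_j\ra$ starts at order $3$. For two types $i,l$, with deviations $X^i,X^l$,
\begin{equation}\label{brp}
\tfrac d{dt}\la M_j^{p^i},M_j^{p^l}\ra=\eps^2\kappa(\delta_{il}p^i_j-p^i_jp^l_j)+O\big(\eps^2(\|X^i_0\|+\|X^l_0\|)\big).
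\end{equation}
\end{lemma}
\bpf The pair $(u_j,v_j)$ is a continuous semimartingale in the dual of a polynomially weighted Sobolev space, on which $h_j$ and $p_j$ are locally smooth. So It\^o's formula applies. With $e=h_j-a$, it gives the drifts and the listed brackets as rational functions, with denominators close to $1$, of $\eps^2$ and of finitely many integrals
\[
\int\varrho(U+W_k)\,\chi(\cdot-e)\,dx,\qquad\int\varrho(U+W_k)\,V_k\,\chi(\cdot-e)\,dx,\qquad|k|\le1 .
\]
Here $\varrho$ is smooth and $\chi$ is a product of derivatives of $\psi$ and $\varphi$. All derivatives of $\chi$ are integrable against $\omega$ (Section \ref{appwave}), which gives the form of the Taylor terms.

The quantity $p_j-b$, the drift of $V$ and the second bracket in \eqref{brX} are all linear in $V$. In particular the bracket of $V$ with itself does not enter the drift of $p_j$. This gives the claimed dependence on $V$.

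The drift in \eqref{eqX} vanishes at $X=0$. By \eqref{lin}, the first order part of the drift of $(h_j,p_j)$ is thus obtained by testing $\mathcal AX_0+\frac12(\Delta X)_0$ against $(\psi,\varphi)$. These functions annihilate the range of $\mathcal A$, so $\alpha_j$ and $\tilde\alpha_j$ start at order $2$. Finally, to leading order $dM^h_j=dM^u_j(\psi)$ and $dM^p_j=dM^v_j(\varphi)-p_j\,dM^u_j(\varphi)$. The leading terms of the brackets now follow from \eqref{types}.\epf

For a deterministic number $\lambda$, to be chosen in Section \ref{secav}, we put
\[
Z_j(t)=e^{ch_j(t)-\lambda t},\qquad Y_j(t)=Z_j(t)\,p_j(t),
\]
so that $Z_j$ is the sum of the $Y_j$ over the types. The {\em error} $F_j$ is defined by
\begin{equation}\label{eqY}
dY_j=\big(\tfrac12\Delta Y_j+F_j-\lambda Y_j\big)dt+dM^Y_j,\qquad dM^Y_j=cY_j\,dM^h_j+Z_j\,dM^p_j .
\end{equation}
The next lemma is the reason for the choice of the exponent $c$.

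\begin{lemma}\label{CH}
There is an admissible polynomial $Q_F$ in $X_{-1},X_0,X_1$, with terms of orders $2$, $3$ and $4$ and invariant under the reflection $k\mapsto-k$, such that in any frame $(j,a,b)$ in which these deviations are small,
\[
F_j=e^{ca-\lambda t}\Big(Q_F(X)+O\big((\eps+\max_{|k|\le1}\|X_k\|)^5\big)\Big).
\]
Its part of order $2$ is the sum of a constant multiple of $b\eps^2$ and of a quadratic form that vanishes whenever $X_k=\Pi X_k$ for all $k$.
\end{lemma}
\bpf Everything except the vanishing follows from Lemma \ref{ito} and the symmetry of the model. For the vanishing we set $\eps=0$ and evaluate $F_j$ on the configurations $u_k=U(\cdot-h_k)$, $v_k=p_ku_k$. There the drift of $(u,v)$ is $\frac12\Delta(u,v)$. With $e_k=h_k-h_j$, differentiation of \eqref{hp} gives
\[
\frac{F_j}{Z_j}=\frac12\sum_{k=j\pm1}\Big(p_j\big[c\la U(\cdot-e_k)-U,\psi\ra-(e^{ce_k}-1)\big]+(p_k-p_j)\big[\la U(\cdot-e_k),\varphi\ra-e^{ce_k}\big]\Big).
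\]
By \eqref{const} and an integration by parts,
\begin{equation}\label{miracle}
\la-U',\psi\ra=\la U,\varphi\ra=1,\qquad\la U'',\psi\ra=\la-U',\varphi\ra=c .
\end{equation}
Hence the first square bracket is $O(|e_k|^3)$ and the second is $O(e_k^2)$. Thus $F_j$ vanishes to third order on a manifold whose tangent space at $X=0$ is the range of $\Pi$. As $F_j$ has no linear part, its quadratic part vanishes on this space.\epf

\section{Expansion around the planar wave}\label{secexp}
We use three scales, all of them small powers of $N$:
\[
\Lambda_0=N^\delta,\qquad\Lambda_1=\Lambda_0^D,\qquad\Lambda_2=\Lambda_1^D .
\]
When the letter $C$ appears as an exponent, it denotes an absolute constant, independent of $\delta$ and $D$. Only finitely many such exponents occur. We first take $D$ larger than four times each of them, and then $\delta>0$ so small that $\Lambda_2^D\le\eps^{-1/8}$. Thus
\begin{equation}\label{scales}
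\Lambda_0^C\Lambda_1^{-1/4}\to0,\qquad\Lambda_1^C\Lambda_2^{-1/4}\to0,\qquad\Lambda_2^C\eps^{1/4}\to0 .
\end{equation}
As a prefactor, $C$ may depend on all fixed data. Throughout, $N$ is large, and $O(N^{-\infty})$ means smaller than every power of $N$. A polynomial is {\em $\Lambda$-local} if its total mass is at most $\Lambda^C$ and it involves only the $X_k$ with $|k|\le\Lambda^C$.

Assume that $|\lambda|\le\Lambda_2^C\eps^2$. Fix $T>0$ and a large $K$. We write $X^{j,t}(r)$ for the deviation at time $t+r$ in the frame $(j,h_j(t),p_j(t))$, and $X^j(t)=X^{j,t}(0)$. Let $\tau$ be the minimum of $TN^2$ and the first time at which, for some type and some $j\ne k$, one of the following fails:
\begin{gather}
K^{-1}<Z_j<K,\label{s1}\\
|h_j-h_k|+|p_j-p_k|<\Lambda_0\,\eps\,|j-k|^{1/2},\label{s2}\\
\|X^j_0(t)\|<\Lambda_0\,\eps .\label{s3}
\end{gather}
For $t\le\tau$ we then have $|h_j|\le N^3$ and $\|X^j_k(t)\|\le C\Lambda_0\eps(1+|k|)$.

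We first bound the noise. Let $\zeta^u_j$ solve $d\zeta=(\frac12\partial_x^2+c\partial_x-1)\zeta\,dt+dM^u_j$ with $\zeta(0)=0$, and define $\zeta^v_j$ likewise.

\begin{lemma}\label{noise}
There is an event $\Omega_0$ with $\P(\Omega_0^c)=O(N^{-\infty})$ on which the following holds for all types, all $j$, $t\le(T+1)N^2$ and $|a|\le N^3$. The functions $\zeta^u_j(t)$ and $\zeta^v_j(t,\cdot+a)/\omega$ have norm at most $\Lambda_0^{1/4}\eps$ in the H\"older space $C_b^{1/4}(\R)$, and they are continuous in $t$ in the supremum norm.
\end{lemma}
\bpf Since $|f(u)|\le C\min(u,1-u)$, there is $\rho>0$ with $\E u_j(t,x)\le Ce^{Ct-\rho x}$ and $\E(1-u_j(t,x))\le Ce^{Ct+\rho x}$. Let $(\Gamma,\varpi)$ be $(u(1-u),1)$ in the case of $\zeta^u$, and $(v(1-v),(1+x^-)^{-2})$ in the case of $\zeta^v$. In both cases $\Gamma\le1$ and $\int\E\Gamma\,\varpi\,dx\le CN^2$ on our time interval.

An increment of $\zeta$ between nearby points $(t,x)$ and $(t',x')$ is the stochastic integral of a kernel $\mathsf k$ with $\iint\mathsf k^2\le C\mathsf d$, where $\mathsf d=|t-t'|^{1/2}+|x-x'|$. By the Burkholder--Davis--Gundy (BDG) and Jensen inequalities, its $q$-th moment is at most $C_q\eps^q\mathsf d^{q/2-1}\iint\mathsf k^2\,\E\Gamma$. The same holds for $\zeta$ itself with $\mathsf d=1$.

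Apply the Garsia--Rodemich--Rumsey inequality on each unit square of space-time, and sum over squares and lines with the weight $\varpi$. For large $q$, the weighted sum of the $q$-th powers of the local H\"older norms, with exponents $1/4$ in $x$ and $1/8$ in $t$, has expectation at most $C_q\eps^qN^5$. Since $\varpi(x+a)^{-1/q}\le CN^{6/q}\omega(x)$ and $q$ is arbitrary, Markov's inequality gives the result.\epf

We write $\E_t$ for the conditional expectation given $\mathcal F_t$. By Doob's inequality, the probability of
\[
\Omega_1:=\Omega_0\cap\Big\{\sup_t\P(\Omega_0^c\,|\,\mathcal F_t)\le N^{-10}\Big\}
\]
tends to $1$.

\begin{lemma}\label{apriori}
Let $\Lambda\in\{\Lambda_0,\Lambda_2\}$ and $X=X^{j,t}$. On $\Omega_0$, for $t\le\tau$ and $r\le2\Lambda$,
\begin{equation}\label{mild}
X(r)=S_rX(0)+I(r)+\int_0^rS_{r-r'}R(r')\,dr',\qquad I(r)=\int_0^rS_{r-r'}\,dM(t+r'),
\end{equation}
with
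\[
\|I_k(r)\|\le C(1+r)\Lambda_0^{1/4}\eps,\qquad\|X_k(r)\|\le\Lambda^C\eps(1+|k|)^2,\qquad\|R_k(r)\|\le\Lambda^C\eps^2(1+|k|)^4 .
\]
If $r\ge1$ and $|e|\le1$, then also $\|X_k(r,\cdot+e)-X_k(r)\|\le\Lambda^C\eps|e|^{1/4}(1+|k|)^4$.
\end{lemma}
\bpf Equation \eqref{mild} is the mild form of \eqref{eqX}. With $\zeta=(\zeta^u,\zeta^v-b\zeta^u)$ read in the frame,
\[
I(r)=\zeta(t+r)-S_r\zeta(t)+\int_0^rS_{r-r'}\Big(1+\tfrac12\Delta+\mathrm{diag}\big(f'(U),g(U)\big)\Big)\zeta(t+r')\,dr' .
\]
This defines $I$ for all $t$ simultaneously, and gives its bound because $S_r$ is uniformly bounded.

Let $r_*$ be the first $r$ with $\max_k\|u_k(t+r)-U(\cdot-h_k(t))\|_\infty\ge\eps^{3/4}$. Up to $r_*\wedge2\Lambda$ we have $|W_k|\le C\eps^{3/4}(1+|k|)$, so the first component of $R_k$ is $O(\eps^{3/2}(1+|k|)^2)$. Then \eqref{mild} gives $|W_k|\le\Lambda^C\eps(1+|k|)^2$. Using this with $k=0$ for every $j$, we see by continuity that $r_*>2\Lambda$. The second component of $R$ is $O(|W|)$ since $|V|\le1$, so \eqref{mild} also gives the bound for $V$. The bound for $R$ follows.

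Finally, $X_k-\zeta_k$ solves a heat equation in $x$ whose source has norm at most $\Lambda^C\eps(1+|k|)^4$. For $r\ge1$ its $x$-derivative obeys a bound of the same form. Together with Lemma \ref{noise} this proves the last claim.\epf

Let $\xi=\xi^\Lambda$ be the centred Gaussian field with no $V$-component whose $W$-component has covariance
\[
\sigma^2\eps^2\int_0^\Lambda\!\!\int S_r(z_1,z)S_r(z_2,z)\,U(1-U)(z)\,dz\,dr=O(\Lambda\eps^2).
\]
Here $dz$ is Lebesgue measure times counting measure. We write $\mathbf E$ for the expectation over $\xi$.

\begin{proposition}\label{expansion}
Let $\Lambda\in\{\Lambda_0,\Lambda_2\}$, and let $Q$ be an admissible $\Lambda$-local polynomial with all orders in $[m,4]$. There is a polynomial $\mathcal TQ$ with the same properties such that, for $X=X^{j,t}$ and $r\in\{0,\Lambda\}$,
\[
\E_tQ(X(r+\Lambda))=\E_t\,\mathcal TQ(X(r))+O(\Lambda^C\eps^5)\qquad\text{on }\Omega_1\cap\{t<\tau\}.
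\]
If $Q_m$ is the part of order $m$ of $Q$, then that of $\mathcal TQ$ is $X\mapsto\mathbf EQ_m(S_\Lambda X+\xi)$, up to $O(N^{-\infty})$. The map $\mathcal T$ commutes with the reflection $k\mapsto-k$, and does not depend on $\lambda$, $K$, $T$ or the type.
\end{proposition}
\bpf It suffices to treat one monomial $Q$. We prove the statement for every duration $\rho\le\Lambda$ in place of $\Lambda$, with bounds proportional to the mass of $Q$. We cut the kernels $\pi_\rho$ at distance $\Lambda^2$ whenever needed, which costs $O(N^{-\infty})$.

Fix $z_1,\dots,z_i$. For $0\le\rho'\le\rho$ let $x_n(\rho')$ be the appropriate component of $(S_{\rho-\rho'}X(r+\rho'))(z_n)$. These are bounded semimartingales with drifts $(S_{\rho-\rho'}R)(z_n)$. The bracket of $x_n$ and $x_{n'}$ has as its rate the integral of $S_{\rho-\rho'}(z_n,z)S_{\rho-\rho'}(z_{n'},z)$ against one of the densities \eqref{brX}. Apply It\^o's formula to $x_1\cdots x_i$, integrate against $\mu$, and expand $R$ in powers of $W$. Keeping the terms of order at most $4$, we get
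\begin{equation}\label{rec}
\E_tQ(X(r+\rho))=\E_tQ(S_\rho X(r))+\int_0^\rho\E_tQ^{[\rho-\rho']}(X(r+\rho'))\,d\rho'+O(\Lambda^C\eps^5).
\end{equation}
By Lemma \ref{gap}, $Q^{[\rho]}$ is a polynomial whose mass is at most $C(1+\rho^{-1/2})$ times that of $Q$. The discarded terms are bounded by Lemma \ref{apriori} on $\Omega_0$, and contribute at most $\Lambda^C\P(\Omega_0^c|\mathcal F_t)$ off $\Omega_0$.

Every monomial of $Q^{[\rho]}$ has as many factors $V$ as $Q$. It has higher order than $Q$, unless it arises by replacing two factors $W$ with the term $\sigma^2\eps^2U(1-U)$ of \eqref{brX}. In that case it has the same order and two factors fewer. So the iteration of \eqref{rec} stops after a bounded number of steps, and defines $\mathcal TQ$. The steps that preserve the order are exactly the recursion for the moments of the linear equation with Gaussian noise of intensity $\sigma^2\eps^2U(1-U)$ in its first component. This identifies the part of order $m$.\epf

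\section{Averaging of the error}\label{secav}
For $y\in\R^{\Z_N}$ we use the H\"older norm
\[
\|y\|_*=\max_j|y_j|+\max_{j\ne k}\frac{|y_j-y_k|}{\eps|j-k|^{1/2}}\ \le\ 3\min\big(\eps^{-1}|y|_\infty,\ |y|_\infty+N|\nabla y|_\infty\big).
\]
A process $A=(A_j(t))$ is called {\em negligible} if
\[
\sup_{t\le\tau}\Big\|\int_0^tP_{t-r}A(r)\,dr\Big\|_*\to0\quad\text{in probability.}
\]
We write $A\sim A'$ if $A-A'$ is negligible. The aim of this section is

\begin{theorem}\label{averaging}
There is a deterministic $\lambda=O(\Lambda_0^C\eps^2)$, independent of $K$, $T$ and the type, such that $F\sim\lambda Y$.
\end{theorem}

We prepare the proof with some criteria. Pathwise bounds are understood to hold on $\Omega_1$, uniformly in $j$ and $t<\tau$. We write $\theta\cdot A=\sum_j\theta_jA_j$ for deterministic $\theta$.

\begin{lemma}\label{conv}
Let $B>0$ be deterministic, and let $M_j$ be continuous martingales with $d\la\theta\cdot M\ra\le B^2\eps^2|\theta|_2^2\,dt$ for all $\theta$. Then $\sup_{t\le TN^2}\|\int_0^tP_{t-r}dM(r)\|_*\le B\Lambda_0^{1/4}$ with probability tending to $1$.
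\end{lemma}
\bpf By BDG and \eqref{rw2}, each of the quantities in the definition of $\|\cdot\|_*$ has $L^q$-norm at most $C_qB$. Take a union bound over $j$, $k$ and a time grid of mesh $N^{-10}$. The increments between grid points are controlled by BDG as well.\epf

\begin{lemma}\label{crit}
Let $1\le\ell\le\eps^{-1/4}$. A process $A$ is negligible in each of the following cases.
\begin{itemize}
\item[(a)] $A=o(\eps^4)$.
\item[(b)] $A=\nabla J$ with $|J|\le\eps^{5/2}$.
\item[(c)] $A(t)$ is $\Delta J(t)$, or $J(t)\mathbf 1_{\{t<\ell\}}$, or $J(t)-J(t-\ell)\mathbf 1_{\{t\ge\ell\}}$, with $|J|\le\eps^{3/2}$.
\item[(d)] $A$ is adapted, bounded by a power of $N$ and zero before time $\ell$. Moreover $\E_tA(t+\ell)=0$ and $\|\theta\cdot A(t)\|_{L^q}\le C_q\eps^{3/2}|\theta|_2$ for all $t,q,\theta$.
\item[(e)] $A$ is the drift of a continuous semimartingale $J$ such that, almost surely on $[0,\tau]$, $|J|\le\eps^{3/2}$ and $d\la J_j\ra\le\eps^5dt$.
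\end{itemize}
\end{lemma}
\bpf Put $y(t)=\int_0^tP_{t-r}A(r)dr$. By \eqref{rw1}, the integrals over $[0,TN^2]$ of $|\pi_r|_1$, $|\nabla\pi_r|_1$ and $|\Delta\pi_r|_1$ are $O(N^2)$, $O(N)$ and $O(\log N)$. In cases (a) and (b) this gives $|y|_\infty+N|\nabla y|_\infty\to0$. In case (c) it gives $|y|_\infty\le C\ell\eps^{3/2}\log N=o(\eps)$, where we use $P_{r+\ell}-P_r=\frac12\int_r^{r+\ell}\Delta P_{r'}dr'$ for the third form.

In case (d), cut time into blocks of length $\ell$. The integrals over the even blocks are martingale differences, and so are those over the odd blocks. Burkholder's inequality gives
\[
\Big\|\int\theta(r)\cdot A(r)\,dr\Big\|_{L^q}\le C_q\ell^{1/2}\eps^{3/2}\Big(\int|\theta(r)|_2^2\,dr\Big)^{1/2}.
\]
We conclude by the union bound of Lemma \ref{conv}, with $B=(\ell\eps)^{1/2}$ and a sufficiently fine polynomial grid.

In case (e), if $M$ is the martingale part of $J$, then
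\[
y(t)=J(t)-P_tJ(0)+\tfrac12\int_0^tP_{t-r}\Delta J\,dr-\int_0^tP_{t-r}\,dM .
\]
The first three terms are $o(\eps)$ in the supremum norm. Since $|\theta|_1\le\eps^{-1}|\theta|_2$, Lemma \ref{conv} applies to the last one with $B=\eps^{1/2}$.\epf

The next three propositions deal with the orders $2$, $3$ and $4$ in turn. Put $s=\nabla h$ and $\tilde s=\nabla p$. A {\em cubic term} is a process of the form
\begin{equation}\label{cubic}
\mathcal K_j=Y_j\big(c_3(s)+\eps^2c_1(s)\big)+Z_j\big(\tilde c_3(s,\tilde s)+\eps^2\tilde c_1(\tilde s)\big).
\end{equation}
Here $c_n$ and $\tilde c_n$ are deterministic homogeneous polynomials of degree $n$ in the $s_{j+k},\tilde s_{j+k}$ with $|k|\le\Lambda_0^C$, and $\tilde c_3$ is linear in $\tilde s$. Their coefficients are at most $\Lambda_0^C$ in absolute value and do not depend on $j$. Each of the four is required to be invariant under the reflection
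\[
(s_{j+k},\tilde s_{j+k})\mapsto-(s_{j-k-1},\tilde s_{j-k-1}).
\]
Being odd, it then vanishes on constant fields. That is, {\em its coefficients sum to zero}.

\begin{proposition}\label{order2}
There are a number $\lambda_1=O(\Lambda_0\eps^2)$, a cubic term $\mathcal K$ and an admissible $\Lambda_0$-local polynomial $Q^{(1)}$ of order $4$, with coefficients independent of $\lambda$, such that
\[
F_j\sim e^{-2\lambda\Lambda_0}\lambda_1Y_j+\mathcal K_j+Z_jQ^{(1)}(X^j).
\]
\end{proposition}
\bpf Write $\Lambda=\Lambda_0$ and $\ell=2\Lambda$.

\step1 We replace $F$ by a conditional expectation. By Lemmas \ref{CH} and \ref{apriori}, for $t+\ell\le\tau$,
\[
F_j(t+\ell)=e^{-\lambda\ell}Z_j(t)\,Q_F(X^{j,t}(\ell))+O(\Lambda^C\eps^5).
\]
We claim that Lemma \ref{crit}(d) applies to
\[
A_j(t+\ell)=\mathbf 1_{\{t<\tau\}}Z_j(t)\big(Q_F(X^{j,t}(\ell))-\E_tQ_F(X^{j,t}(\ell))\big).
\]
It suffices to show that on $\{t<\tau\}$ the sum $\sum_j\theta_jZ_j(t)Q_F(X^{j,t}(\ell))$ is within $C_q\Lambda^C\eps^2|\theta|_2$ in $L^q$ of an $\mathcal F_t$-measurable variable. The event $\Omega_0^c$ contributes $O(N^{-\infty})|\theta|_2$. Errors of size $\Lambda^C\eps^3$ on each line are allowed, because $|\theta|_1\le\eps^{-1}|\theta|_2$. So only the quadratic form in $Q_F$ matters.

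Apply It\^o's formula to a product $x_1x_2$ as in the proof of Proposition \ref{expansion}, with $r=0$ and $\rho=\ell$. The initial value is $\mathcal F_t$-measurable. The drift terms are $O(\Lambda^C\eps^3)$, and the bracket is deterministic up to $O(\Lambda^C\eps^3)$. After summation over $j$, what remains are stochastic integrals against the noises $M^u_k,M^v_k$. By Lemmas \ref{apriori} and \ref{gap}, on $\Omega_0$ their integrands at time $t+\rho'$ have $L^2(dx)$-norm at most
\[
\Lambda^C\eps\big(1+(\ell-\rho')^{-1/4}\big)\sum_j|\theta_j|\sum_{|k'|\le1}\pi_{\ell-\rho'}(j+k'-k).
\]
The noises on different lines are orthogonal and have intensity $O(\eps^2)$. By Young's inequality the total bracket is at most $\Lambda^C\eps^4|\theta|_2^2$, and BDG proves the claim.

With parts (a) and (c) of Lemma \ref{crit} we obtain
\begin{equation}\label{cond}
F_j(t)\sim e^{-\lambda\ell}Z_j(t)\,\E_tQ_F(X^{j,t}(2\Lambda)).
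\end{equation}

\step2 We apply Proposition \ref{expansion} twice. By Lemma \ref{gap},
\begin{equation}\label{slow}
S_\Lambda X=P_\Lambda\Pi X+O(N^{-\infty}).
\end{equation}
So by Lemma \ref{CH} the part of order $2$ of $\mathcal TQ_F$ equals $\lambda_1b+O(N^{-\infty})$, for a number $\lambda_1=O(\Lambda\eps^2)$. Let $Q$ be the sum of its parts of orders $3$ and $4$. Then
\[
\E_tQ_F(X^{j,t}(2\Lambda))=\lambda_1p_j(t)+\mathcal TQ(X^j(t))+O(\Lambda^C\eps^5).
\]
By \eqref{slow} again, the part of order $3$ of $\mathcal TQ$ is, up to $O(N^{-\infty})$, a polynomial in the numbers $\la W_k,\psi\ra$ and $\la V_k,\varphi\ra$. It is admissible and reflection invariant, and consists of terms of degree $3$ and of $\eps^2$ times terms of degree $1$.

Substitute $h_{j+k}-h_j$ and $p_{j+k}-p_j$ for these numbers. By \eqref{lin} and Lemma \ref{ito}, this changes the value by an admissible $\Lambda$-local polynomial of order $4$ plus $O(\Lambda^C\eps^5)$. Writing the differences as sums of gradients and multiplying by $Z_j$, we get a cubic term. Finally, on the terms of orders $3$ and $4$ the factor $e^{-\lambda\ell}$ in \eqref{cond} may be dropped, at a cost $O(\Lambda_2^C\eps^5)$.\epf

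Gradients relax slowly, so a short delay does not remove the cubic term. We use a corrector of long range instead.

\begin{proposition}\label{order3}
For every cubic term $\mathcal K$ there is an admissible $\Lambda_1$-local polynomial $Q^{(2)}$ of order $4$, independent of $\lambda$, such that $\mathcal K_j\sim Z_jQ^{(2)}(X^j)$.
\end{proposition}
\bpf Define Wick products by
\[
\wick{s_ks_ls_n}=s_ks_ls_n-\nu\eps^2(\delta_{kl}s_n+\delta_{kn}s_l+\delta_{ln}s_k),\qquad
\wick{s_ks_l\tilde s_n}=(s_ks_l-\nu\eps^2\delta_{kl})\tilde s_n,
\]
and by linearity. In \eqref{cubic} we may replace $c_3,\tilde c_3$ by $\wick{c_3},\wick{\tilde c_3}$. This changes only $c_1$ and $\tilde c_1$, which remain reflection invariant.

\step1 {\em The linear terms.} Since the coefficients of $c_1$ sum to zero, $c_1(s)=\nabla J_j$, where $J_j$ is a linear form in the $s_{j+k}$ with range and coefficients at most $\Lambda_0^C$. Then
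\[
\eps^2Y_jc_1(s)=\nabla(\eps^2YJ)_j-\eps^2J_{j+1}\nabla Y_j .
\]
The first term is negligible by Lemma \ref{crit}(b). In the second, $\nabla Y_j=Z_j(cp_js_j+\tilde s_j)+O(\Lambda_0^C\eps^2)$. By \eqref{lin} that term is therefore $Z_j$ times an admissible polynomial of order $4$, up to $O(\Lambda_0^C\eps^5)$. The term with $\tilde c_1$ is treated in the same way.

\step2 {\em The corrector.} Let $\wick{c_3}_r$ and $\wick{\tilde c_3}_r$ be obtained by applying $P_r$ to each of the three indices of the Wick products. Put
\[
\Theta^r_j=Y_j\,\wick{c_3}_r+Z_j\,\wick{\tilde c_3}_r,\qquad J_j=\int_0^N\Theta^r_j\,dr .
\]
By Lemma \ref{ito}, the leading drifts of $s$ and $\tilde s$ are $\frac12\Delta s$ and $\frac12\Delta\tilde s$. The leading rate of $\la s_k,s_l\ra$ is $-\nu\eps^2\Delta_k\delta_{kl}$, and that of $\la s_k,\tilde s_l\ra$ is zero. Under these leading terms, the drift of each Wick product is $\frac12(\Delta_k+\Delta_l+\Delta_n)$ applied to it. Hence the drift of $\Theta^r_j$ is $\partial_r\Theta^r_j+E^r_j$, where $E^r_j$ collects the terms that contain
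\begin{itemize}
\item[(i)] the drift of the prefactor $Y_j$ or $Z_j$, which is $O(\Lambda_0^C\eps)$;
\item[(ii)] the drift $\nabla\alpha$ or $\nabla\tilde\alpha$ of one factor, where $\alpha,\tilde\alpha=O(\Lambda_0^C\eps^2)$;
\item[(iii)] the non-leading part of the bracket of two factors, which is $O(\Lambda_0^C\eps^3)$ on each line;
\item[(iv)] the bracket of the prefactor with one factor, which is $O(\eps^2)$ and involves only line $j$.
\end{itemize}

\step3 {\em Estimates.} The coefficients of $c_3$ and of $\tilde c_3$ sum to zero. So we may subtract from each monomial the one with all indices equal to $j$, and telescope. This writes $c_3$ and $\tilde c_3$ as combinations, of total weight at most $\Lambda_0^C$, of monomials in which one factor carries an additional $\nabla$.

Put $\bar r=1+r$. By \eqref{s2} and \eqref{rw1}, for $r\le N$,
\[
|P_rs|+|P_r\tilde s|\le C\Lambda_0\eps\,\bar r^{-1/4},\quad\eps^2|\pi_{2r}|_\infty\le C\eps^2\bar r^{-1/2},\quad|\nabla\pi_r|_1\le C\bar r^{-1/2},\quad|\nabla\pi_r|_2\le C\bar r^{-3/4}.
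\]
The second bound says that a smoothed Wick constant counts like two smoothed factors. The third is used for (ii), and the fourth for brackets. In each bound the additional $\nabla$ gains a factor $\bar r^{-1/2}$. Consequently
\[
|\Theta^r_j|\le\Lambda_0^C\eps^3\bar r^{-5/4},\qquad\big(\tfrac d{dt}\la\Theta^r_j\ra\big)^{1/2}\le\Lambda_0^C\eps^3\bar r^{-5/4}.
\]
The terms (i)--(iv) are at most $\Lambda_0^C\eps^4$ times $\bar r^{-5/4}$, $\bar r^{-3/2}$, $\bar r^{-9/4}$ and $\bar r^{-7/4}$ respectively.

\step4 Since $\bar r^{-5/4}$ is integrable, Lemma \ref{crit}(e) applies to $J$. Its drift $\Theta^N-\Theta^0+\int_0^NE^rdr$ is therefore negligible. By Step 3 and \eqref{scales}, $\Theta^N$ and $\int_{\Lambda_1}^NE^rdr$ are $o(\eps^4)$. Thus
\[
\Theta^0\sim\int_0^{\Lambda_1}E^r\,dr .
\]
On the right side we cut $\pi_r$ at distance $\Lambda_1^2$, and replace every factor by its leading Taylor term in $X^j(t)$, as given by Lemma \ref{ito}. The result is $Z_j$ times a $\Lambda_1$-local polynomial of order $4$, with an error $O(\Lambda_2^C\eps^5)$ which includes the terms with $\lambda$. The polynomial is admissible, because each term contains exactly one quantity that involves the type, and by Lemma \ref{ito} this quantity contributes either $b$ or one factor $V$.\epf

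\begin{proposition}\label{order4}
For every admissible $\Lambda_1$-local polynomial $Q$ of order $4$ there is a number $\lambda_2=O(\Lambda_1^C\eps^4)$, independent of $\lambda$, such that $Z_jQ(X^j)\sim\lambda_2Y_j$.
\end{proposition}
\bpf Write $\Lambda=\Lambda_2$. For any deviation $X$ put $\widehat X_k=X_k-\Pi X_0$.

\step1 Let $X=X^{j,t}(\Lambda)$. Let $e$ and $\tilde e$ be the increments of $h_j$ and $p_j$ over $[t,t+\Lambda]$, which are $O(\Lambda^C\eps)$. In the new frame the deviation is
\[
X^j_k(t+\Lambda)=\big(W_k(\cdot+e)+U(\cdot+e)-U,\ \ (V_k-\tilde e\,(U+W_k))(\cdot+e)\big).
\]
By \eqref{lin} and the H\"older bound of Lemma \ref{apriori}, this is $\widehat X_k+O(\Lambda^C\eps^{5/4})$ for $k$ in the range of $Q$. Hence, for $t+\Lambda\le\tau$,
\[
\big(Z_jQ(X^j)\big)(t+\Lambda)=Z_j(t)\,Q(\widehat X)+O(\Lambda^C\eps^{17/4}),
\]
with $b=p_j(t)$ on the right. The main term is $O(\Lambda^C\eps^4)$ on $\Omega_0$. So Lemma \ref{crit}(d) applies to its centred version, simply because $|\theta|_1\le\eps^{-1}|\theta|_2$. As in \eqref{cond} we may thus replace it by its conditional expectation. Proposition \ref{expansion}, applied to $X\mapsto Q(\widehat X)$, then gives
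\begin{equation}\label{last}
Z_j(t)Q(X^j(t))\sim Z_j(t)\,\mathbf EQ\big(\widehat{S_\Lambda X^j(t)}+\widehat\xi\,\big).
\end{equation}

\step2 By \eqref{slow}, \eqref{lin} and the bound on $P_\Lambda s$ and $P_\Lambda\tilde s$ in the previous proof, the first field in \eqref{last} has norm at most $\Lambda_1^C\eps\Lambda^{-1/4}$ on the range of $Q$.

The variance of the second field does not grow with $\Lambda$. Indeed, let $G_r$ be the kernel of the first component of $e^{r\mathcal A}$. Then $\widehat\xi_k(x)$ is the integral, against white noise in $(r,y,l)$ of intensity $O(\eps^2)$, of
\[
\pi_r(k-l)\big(G_r(x,y)+U'(x)\psi(y)\big)-\big(\pi_r(k-l)-\pi_r(-l)\big)U'(x)\psi(y).
\]
By Lemma \ref{gap}, $G_r(x,\cdot)+U'(x)\psi$ has $L^1$-norm $O(e^{-\gamma r})$ and supremum $O(1+r^{-1/2})$. With \eqref{rw2} this gives $\mathbf E\,\widehat\xi_k(x)^2\le C\eps^2(1+|k|)$.

The expectation in \eqref{last} is therefore $\mathbf EQ(\widehat\xi\,)+O(\Lambda_1^C\Lambda_2^{-1/4}\eps^4)$, and the error is $o(\eps^4)$ by \eqref{scales}. Since $Q$ is admissible and $\xi$ has no $V$-component, $\mathbf EQ(\widehat\xi\,)=\lambda_2b=\lambda_2p_j(t)$ with a deterministic $\lambda_2=O(\Lambda_1^C\eps^4)$.\epf

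\noindent{\sc Proof of Theorem \ref{averaging}:} Take $\lambda_1$, $\mathcal K$ and $Q^{(1)}$ from Proposition \ref{order2}, then $Q^{(2)}$ from Proposition \ref{order3}, and then $\lambda_2$ from Proposition \ref{order4} with $Q=Q^{(1)}+Q^{(2)}$. By construction the numbers $\lambda_1,\lambda_2$ do not depend on $\lambda$, $K$, $T$ or the type, and
\[
F\sim(e^{-2\lambda\Lambda_0}\lambda_1+\lambda_2)\,Y .
\]
For $\lambda:=\lambda_1-2\Lambda_0\lambda_1^2+\lambda_2$ the coefficient on the right is $\lambda+O(\Lambda_1^C\eps^6)$. Lemma \ref{crit}(a) completes the proof.\epf

\section{Removal of the stopping time and proof of Theorem \ref{main}}\label{secend}
Let $\lambda$ be as in Theorem \ref{averaging}, and put
\[
\bar Y(t)=P_tY(0)+\int_0^{t\wedge\tau}P_{t-r}\,dM^Y(r).
\]
By \eqref{eqY} and Theorem \ref{averaging},
\begin{equation}\label{close}
\sup_{t\le\tau}\|Y(t)-\bar Y(t)\|_*\to0\quad\text{in probability.}
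\end{equation}
By Lemma \ref{ito} and \eqref{s3}, the $M^Y_j$ are orthogonal for different $j$, and before $\tau$
\begin{equation}\label{brY}
\tfrac d{dt}\la M^{Y^i}_j,M^{Y^l}_j\ra=\eps^2\Big(c^2\nu Y^i_jY^l_j+\kappa(\delta_{il}Z_jY^i_j-Y^i_jY^l_j)+O(\Lambda_0\eps)\Big).
\end{equation}

\begin{lemma}\label{boot}
With probability tending to $1$, either $\tau=TN^2$ or $Z_j(\tau)\in\{K^{-1},K\}$ for some $j$.
\end{lemma}
\bpf We show that \eqref{s2} and \eqref{s3} still hold at time $\tau$. The norm $\|Y(0)\|_*$ is bounded by \eqref{init}, and $P_t$ contracts this norm. So Lemma \ref{conv}, \eqref{brY} and \eqref{close} give $\|Y^i(\tau)\|_*\le C\Lambda_0^{1/4}$ for all $i$, with probability tending to $1$. As $Z_j\in[K^{-1},K]$, this implies \eqref{s2} with $C\Lambda_0^{1/4}$ in place of $\Lambda_0$.

For \eqref{s3} we work on $\Omega_0$. Put $r=\tau\wedge\Lambda_0^{1/4}$, $t=\tau-r$ and $X=X^{j,t}$. By \eqref{lin} and Lemma \ref{apriori},
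\[
\|X^j_0(\tau)\|\le C\|(1-\Pi)X_0(r)\|+\Lambda_0^C\eps^2\le C\|(S_r(1-\Pi)X(0))_0\|+C\Lambda_0^{1/2}\eps .
\]
If $r=\Lambda_0^{1/4}$, the first term on the right is $O(N^{-\infty})$ by Lemma \ref{gap}. Otherwise $t=0$. Then \eqref{init} gives $\|(1-\Pi)X_k(0)\|\le C\eps^2|k|$, and that term is $O(\Lambda_0\eps^2)$.\epf

\noindent{\sc Completion of the proof of Theorem \ref{main}:}
Put $c_N=c+\lambda/c$, so that $c_N\to c$, and
\[
H^N(t,j/N)=c^{-1}\log Z_j(N^2t),\qquad p^{N,i}(t,j/N)=p^i_j(N^2t).
\]
We interpolate linearly in space, and freeze these fields if some $u_j$ leaves the neighbourhood in which \eqref{hp} is defined. They do not depend on $K$ or $T$. Let $Y^N=e^{cH^N}p^N$, and let $\bar Y^N$ be the rescaled and interpolated version of $\bar Y$.

\step1 By BDG, \eqref{brY} and \eqref{rw2}, the increments of $\bar Y^N$ have $L^q$-norm at most $C_q(|t-t'|^{1/4}+|y-y'|^{1/2})$. Hence $(\bar Y^N,\tau/N^2)$ is tight. Let $(Y^\infty,\tau_\infty)$ be a limit point.

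For a smooth $\theta$, the process $N^{-1}\sum_j\theta(j/N)\bar Y^i_j(N^2t)$ has drift $\frac12\la\bar Y^{N,i},\theta''\ra+o(1)$. In its brackets, the factor $N^2\cdot N^{-2}\cdot\eps^2=N^{-1}$ turns \eqref{brY} into a Riemann sum for \eqref{MP}. All moments are bounded, so by \eqref{close} we may pass to the limit. Thus $Y^\infty$ solves the martingale problem \eqref{MP} up to the stopping time $\tau_\infty$.

\step2 In particular, on $[0,\tau_\infty]$ the sum of the components of $Y^\infty$ coincides with a solution $Z$ of \eqref{SHE}, defined on an extension of the probability space. By Lemma \ref{boot},
\[
\limsup_{N\to\infty}\P\big(\tau\le(T-1)N^2\big)\le\P\big(Z(t,y)\notin(K^{-1},K)\text{ for some }(t,y)\in[0,T]\times\T\big).
\]
The right side tends to $0$ as $K\to\infty$, since $Z$ is continuous and strictly positive.

\step3 As $K$ and $T$ are arbitrary, Steps 1 and 2 and \eqref{close} show that $Y^N$ is tight. They also show that each limit point solves \eqref{MP} up to stopping times that tend to infinity. This gives the existence part of Proposition \ref{limit}. By the uniqueness part, $Y^N$ converges in law to the solution $Y$, and so $(H^N,p^N)\Rightarrow(H,p)$. The two assertions on the profile of the front follow from \eqref{s3} and Step 2.\epf

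\begin{remark}
For $g(u)=(1-u)(u-\vartheta)$ with $0<\vartheta<\frac12$ we have $U(x)=(1+e^x)^{-1}$ and $c=\frac12-\vartheta$. In terms of Euler's Beta function,
\[
\nu=\sigma^2\,\frac{\mathrm B(3-4c,3+4c)}{\mathrm B(2-2c,2+2c)^2},\qquad\kappa=\sigma^2\,\frac{\mathrm B(3-4c,4c)}{\mathrm B(2-2c,2c)^2}.
\]
In general, the two occurrences of $c$ in \eqref{miracle} have a geometric meaning. The first says that the front advances along its normal, and the second says that the types are carried along the same normal. Because the two constants agree, the lineages are exactly the polymers of the equation for $e^{cH}$.

The strong Allee effect is used through the spectral gap of Lemma \ref{gap}. Theorem \ref{main} does not cover a weak Allee effect or purely logistic growth, where rare events in the tip of the wave affect the front \cite{BHK}.
\end{remark}

\section{Appendix}
\subsection{The travelling wave and its spectral gap}\label{appwave}
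Under \eqref{allee} there are a unique $c>0$ and a profile $U$, unique up to translation, with $\frac12U''+cU'+f(U)=0$, $U'<0$, $U(-\infty)=1$ and $U(\infty)=0$; see \cite{FM}. Both end states are saddle points of this differential equation. So $1-U$ and its derivatives decay exponentially at $-\infty$, while $U$ and its derivatives decay at $+\infty$ with exponent $c+\sqrt{c^2-2g(0)}>2c$. It follows that $\psi$, $\varphi$ and all their derivatives are $O(e^{2cx})$ at $-\infty$ and decay exponentially at $+\infty$.

\begin{lemma}\label{gap}
There are $C,\gamma>0$ such that $\|(e^{r\mathcal A}-\Pi)X\|\le Ce^{-\gamma r}\|X\|$ for all pairs $X=(W,V)$ of functions on $\R$ and all $r\ge0$. The two components of $e^{r\mathcal A}$ have nonnegative kernels in $(x,y)$, bounded by $C(1+r^{-1/2})$ and by $C(1+r^{-1/2})\,\omega(x)$ respectively.
\end{lemma}
\bpf Let $\mathcal L$ be one component of $\mathcal A$. Take $(\phi,w)=(-U',1)$ for the first and $(\phi,w)=(U,\omega)$ for the second, so that $\phi>0$ and $\mathcal L\phi=0$. The operator $\phi^{-1}\mathcal L(\phi\,\cdot)$ generates a Brownian motion with the bounded drift $c+\phi'/\phi$. Its invariant law has a density proportional to $\phi^2e^{2cx}$.

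Now $\mathcal Lw$ equals $f'(U)$ in the first case and $g(U)\omega-\frac12c^2e^{-cx}$ in the second. In both cases $\mathcal Lw\le-\gamma'w$ outside a compact set, for some $\gamma'>0$. So $w/\phi$, which is bounded away from $0$, is a Lyapunov function for the diffusion. By Theorem 5.2 in \cite{DMT}, the expectation from $x$ of a function bounded by $w/\phi$ differs at time $r$ from its equilibrium value by at most $Ce^{-\gamma r}w(x)/\phi(x)$. Multiplying by $\phi(x)$ gives the first claim. The kernel bounds follow from the Feynman--Kac formula for $r\le1$, and then from the semigroup property.\epf

\subsection{The random walk kernel}
For $n\in\{0,1,2\}$, $a\ge0$ and $r\le TN^2$, the kernel of $P_r$ on $\Z_N$ satisfies
\begin{equation}\label{rw1}
\sum_k|\nabla^n\pi_r(k)|\,(1+|k|)^a\le C_a(1+r)^{(a-n)/2},\qquad|\nabla^n\pi_r|_\infty\le C(1+r)^{-(n+1)/2}.
\end{equation}
These are the standard estimates on $\Z$, periodized. For $r\le2\Lambda$, the mass of $\pi_r$ beyond distance $\Lambda^2$ is at most $Ce^{-\Lambda}$. Parseval's identity gives, for $\rho\le TN^2$,
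\begin{equation}\label{rw2}
\int_0^\rho|\pi_r|_2^2\,dr+\int_0^\infty|\pi_{r+\rho}-\pi_r|_2^2\,dr\le C\sqrt\rho,\qquad\int_0^\infty|\pi_r(k+\cdot)-\pi_r|_2^2\,dr\le C|k| .
\end{equation}

\subsection{The stochastic heat equation and its polymers}\label{appSHE}
The following facts are classical, see \cite{Wa,Mu,AKQ}. They are stated there on an interval or on the line, and the proofs on the circle are the same.

\begin{proposition}\label{factSHE}
For a continuous initial value $Z(0)>0$, equation \eqref{SHE} has a pathwise unique continuous solution. It is a function of $\eta$, is strictly positive, and has locally bounded moments of all orders. The solution $\mathcal Z(t',y';t,y)$ started at time $t'$ from $\delta_{y'}$ is nonnegative and satisfies the Chapman--Kolmogorov equations, and $Z(t,y)=\int\mathcal Z(0,y';t,y)Z(0,y')dy'$.
\end{proposition}

Following Alberts, Khanin and Quastel \cite{AKQ}, the {\em directed polymer run backwards from $(t,y_0)$} is the continuous process $(B_r)_{0\le r\le t}$ with $B_0=y_0$ whose density given $\eta$, at times $0=r_0<r_1<\dots<r_k=t$, is
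\[
\frac{Z(0,y_k)}{Z(t,y_0)}\prod_{l=1}^k\mathcal Z(t-r_l,y_l;\,t-r_{l-1},y_{l-1}).
\]

\end{document}
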